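\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\st}{\mathrm{st}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Irr}{Irr}
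\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{Unipotent representations, Shintani descent, and endoscopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endoscopic character identities for all unipotent
representations of every split $p$-adic reductive group with connected
center. The exceptional groups are included, and the residue
characteristic is arbitrary. In particular, the unipotent $L$-packets
are stable, and the Kazhdan-Lusztig parametrization of representations
with Iwahori-fixed vectors is the one that endoscopy predicts. The
fundamental lemma for the spherical Hecke algebra is the part of these
identities that concerns spherical representations. The
non-supercuspidal members of a packet are identified by means of
Jacquet modules and graded Hecke algebras. The supercuspidal members
are identified by comparing Shintani descent with endoscopy for base
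change.
\end{abstract}

\maketitle

Fix a finite extension $F$ of $\mathbb{Q}_p$, with residue field of
order $q$, and a split connected reductive group $G$ over $F$ whose
center is connected. The centralizer of a semisimple element $s$ of
the dual group $\hat G$ is then connected, and it is dual to a split
group $H_s$. These are all the endoscopic groups of $G$. The transfer
of orbital integrals has a transpose $\Tr_s$, which carries stable
virtual characters of $H_s(F)$ to virtual characters of $G(F)$.

An unramified Langlands parameter is a pair $\phi=(\sigma,N)$, with
$\sigma\in\hat G$ semisimple, $N\in\Lie\hat G$, and
$\Ad(\sigma)N=q^{-1}N$. Let $A_\phi$ be the component group of its
centralizer modulo $Z(\hat G)$. Lusztig \cite{Lus95b}, extending his
work with Kazhdan \cite{KL}, classified the unipotent representations
by the pairs $(\phi,\rho)$ with $\rho\in\Irr A_\phi$. The local
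Langlands conjecture asks for more than a bijection. It asks for a
labelling $\pi(\phi,\rho)$ of the standard unipotent characters such
that $S_\phi=\sum_\rho\dim\rho\;\pi(\phi,\rho)$ is stable, and such
that
\begin{equation}\tag{$*$}\label{eqn:star}
\Tr_s S^{H_s}_\phi=\sum_{\rho\in\Irr A_\phi}\tr\rho(s)\,\pi(\phi,\rho)
\end{equation}
whenever $s$ centralizes $\phi$. We prove this for every such $G$ and
every $p$ (Theorems \ref{thm:A} and \ref{thm:B}).

Our starting point is the fundamental lemma for the spherical Hecke
algebra. It holds over $F$ by \cite{Ngo,Hales}. Casselman, Cely, and
Hales carried it to large positive characteristic \cite{CCH}; for small
characteristic, see \cite{BI}. Read spectrally, that lemma computes the
coefficients of the spherical representations in $\Tr_sS_\phi^{H_s}$.
The identity \eqref{eqn:star} computes all the coefficients, including
those of supercuspidal representations. It also yields a fundamental
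lemma for the whole Iwahori-Hecke algebra (Corollary \ref{cor:fl}). We
use the existence of transfer \cite{Wal97,Ngo} throughout.

The closest earlier result is due to M{\oe}glin and Waldspurger, who
treat $\mathrm{SO}(2n+1)$ for large $p$ by computing the characters
\cite{MW03,Wal18}. Arthur constructs packets with character identities
for classical groups by comparison with $\mathrm{GL}(n)$ \cite{Art13}.
For general groups and large $p$, stability and endoscopy are known for
Deligne-Lusztig functions \cite{DR,KV}, and Waldspurger has studied
the transfer of depth-zero characters \cite{Wal21}. Reeder verified
the numerical consequence of \eqref{eqn:star} for formal degrees on
exceptional groups \cite{Ree00}. We know of no earlier proof of
\eqref{eqn:star} for the exceptional groups. We do not treat non-split
groups or fields of positive characteristic. For split groups with
disconnected center, we prove only the stable statement (Theorem
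\ref{thm:A}).

The proof runs in the opposite direction to a verification. We
construct the left-hand side of \eqref{eqn:star} by induction, invert
over $A_\phi$, and show that the resulting virtual characters are
irreducible. There are two main points. First, transfer forces the
$p$-adic Hecke algebras to agree with Lusztig's geometric ones, and
this accounts for everything that is not supercuspidal (Sections
\ref{sec:hecke} and \ref{sec:elliptic}). Second, weight each unipotent
discrete series by its formal degree and by the $k$th power of its
Frobenius eigenvalue. The resulting sum is the Shintani descent of a
function that sees only Iwahori-fixed vectors over the unramified
extension of degree $k$. Its endoscopic expansion can therefore be read
off on the split torus, although the sum contains every unipotent
supercuspidal (Section \ref{sec:shintani}).

Several of the tools are borrowed. M{\oe}glin combines transfer with
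Jacquet modules to study packets of classical groups \cite{Moe}. The
use of Lang's theorem in Section \ref{sec:bc} follows Kottwitz
\cite{Kot86}. The use of the Hecke operators of Fargues and Scholze in
Section \ref{sec:disjoint} follows Fu \cite{Fu}. The two facts that we
take from tables are in the appendix.

\section{Parameters and transfer}

This section fixes notation, states the theorems, and reduces them to
simple adjoint groups.

\subsection{virtual characters}

Every reductive group over $F$ below is split and connected, and comes
with a Borel subgroup $B$ and a maximal torus $T\subset B$. We identify
a representation of finite length with its character. Let $R(G)$ be the
complex span of the irreducible characters, and $R^{\st}(G)$ the
subspace of stable elements. The \emph{constituents} of an element of
$R(G)$ are the irreducible characters with nonzero coefficient.
Normalized parabolic induction and restriction are written $i_P$ and
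$r_P$.

An irreducible representation $\pi$ is \emph{unipotent} if, for some
parahoric subgroup $K$ with pro-unipotent radical $K^+$, the space
$\pi^{K^+}$ contains a unipotent representation of $K/K^+$. We use the
following standard facts \cite{Lus95b,MP,FOS22}.

\begin{itemize}
\item[(U1)] $\pi$ is unipotent if and only if its supercuspidal support
is. In that case all constituents of all the spaces $\pi^{K^+}$ are
unipotent, and their cuspidal supports are associate under $G(F)$.
\item[(U2)] Let $G\to\tilde G$ induce an isomorphism of adjoint groups.
The pullback of a unipotent representation is a finite sum of unipotent
representations. If the map is an embedding, every unipotent
representation of $G(F)$ occurs in such a pullback. Two irreducible
representations of $\tilde G(F)$ whose pullbacks share a constituent
differ by a character that is trivial on the image of $G(F)$.
\end{itemize}

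Let $R_u(G)$ be the span of the irreducible unipotent characters, and
$R'_u(G)$ the span of those that are not supercuspidal. Let
$\pr:R(G)\to R'_u(G)$ be the projection that kills all other
irreducible characters.

\subsection{parameters}

A \emph{parameter} is a pair $\phi=(\sigma,N)$ as in the introduction.
Its centralizer in $\hat G$ is $Z_\phi$, and
$A_\phi=\pi_0(Z_\phi/Z(\hat G))$. We write
\[
\sigma=x\cdot\varphi(\mathrm{diag}(q^{-1/2},q^{1/2})),
\]
where $\varphi:\mathrm{SL}_2\to Z_{\hat G}(x)$ is a Jacobson-Morozov
homomorphism for $N$. Let $x=x_cx_r$ be the polar decomposition, with
$x_c$ compact. Then $x_c$ is also the compact part of $\sigma$. We call
$\phi$ \emph{tempered} if $x_r=1$, and \emph{discrete} if it lies in no
proper Levi subgroup. For tempered $\phi$, the group $Z_\phi$ is the
centralizer of $(x,\varphi)$, and $\sigma$ determines $\phi$ up to
conjugacy.

Let $\varpi$ be a uniformizer. An element $\sigma\in\hat T$ defines an
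unramified character of $T(F)$ by
$\chi_\sigma(\lambda(\varpi))=\lambda(\sigma)$. For $z\in Z(\hat G)$,
we also write $\chi_z$ for the corresponding character of $G(F)$.

Let $P$ be a standard parabolic subgroup with Levi factor $M$. Let
$\cP$ be the variety of conjugates $Q$ of $\hat P$, and $\cP^\phi$ the
subvariety where $\sigma\in Q$ and $N\in\Lie Q$. The reductive quotient
of $Q$ is identified with $\hat M$ up to inner automorphism. Thus each
$Q\in\cP^\phi$ gives a parameter $\phi_Q$ for $M$, up to conjugacy. For
semisimple $s\in Z_\phi$, define $\cP^{\phi,s}$ and $s_Q$ in the same
way. We write $\int dQ$ for the integral of a constructible function
against the Euler characteristic. When $P=B$, we write $\cB$ for $\cP$
and set
\[
\beta_\phi=\int_{\cB^\phi}\chi_{\sigma_Q}\,dQ\ \in R(T).
\]

Suppose that $G$ has connected center. The same then holds for its Levi
subgroups, and $Z_{\hat G}(x)$ is connected. For $\rho\in\Irr A_\phi$,
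the generalized Springer correspondence for $Z_{\hat G}(x)$ assigns to
$(N,\rho)$ a \emph{cuspidal support} $(\bL,N_0,\rho_0)$ \cite{Lus84}.
Let $\hat M$ be the centralizer of $Z(\bL)^0$ in $\hat G$. We call
$(\phi,\rho)$ \emph{cuspidal} if $\hat M=\hat G$; then $\phi$ is
discrete. In general $\bL=Z_{\hat M}(x_c)$, and $\rho_0$ is trivial on
$Z(\hat M)=Z(\hat G)Z(\hat M)^0$. So $(x_c,N_0,\rho_0)$ defines a
tempered cuspidal pair $(\phi_0,\rho_0)$ for $M$. The trivial
representation $\rho=1$ has $\hat M=\hat T$.

\subsection{transfer}

Assume that $G$ has connected center. We embed
${}^LH_s=\hat H_s\times W_F$ in ${}^LG$ by inclusion. The
Langlands-Shelstad factor $\Delta$, taken without its discriminant
term, is constant on the pairs $(t,t)$ with $t\in T(F)$ strongly
regular. We normalize that constant to be $1$. With $D$ denoting the
square root of the absolute value of the Weyl discriminant,
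\begin{equation}\label{eqn:transfer}
D(\gamma)\,(\Tr_s\Sigma)(\gamma)
=\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\,D(\gamma_H)\,\Sigma(\gamma_H),
\end{equation}
where $\gamma_H$ runs over stable classes. The map $\Tr_s$ depends only
on $s$ modulo $Z(\hat G)$, and $\Tr_1$ is the identity. We need the
following results of Arthur \cite{Art93,Art96} (see also
\cite[Ch.~XI]{MW16}) and, for (T2), of Hiraga \cite{Hir}.

\begin{itemize}
\item[(T1)] $\Tr_s$ maps $R^{\st}(H_s)$ to $R(G)$. It commutes with
parabolic induction, with twisting by $\chi_z$ for $z\in Z(\hat G)$,
and with isomorphisms. For any group, $i_P$ preserves stability.
\item[(T2)] For any group, $r_P$ preserves stability. The fixed variety
$\cP^s$ is a finite union of $\hat H_s$-orbits. Choose $Q_i$ in the
$i$th orbit so that $Q_i\cap\hat H_s$ is dual to a standard parabolic
subgroup $P_i$ of $H_s$. The Levi factor of $P_i$ is the endoscopic
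group of $M$ attached to $s_i=s_{Q_i}$, and
\[
r_P\circ\Tr_s=\sum_i\Tr^M_{s_i}\circ\, r_{P_i}.
\]
\end{itemize}

For a semisimple group, let $\ang{\cdot,\cdot}$ be the elliptic inner
product on $R(G)$, and let $R_{\el}(G)\subset R(G)$ be the span of
Arthur's elliptic tempered virtual characters. Put
$R_{\el}^{\st}=R_{\el}\cap R^{\st}$. We call $s$ \emph{isolated} if
$H_s$ is semisimple.

\begin{itemize}
\item[(T3)] The inner product is positive definite on $R_{\el}(G)$ and
vanishes on properly induced characters. Irreducible characters with
different supercuspidal supports are orthogonal, and the decomposition
by supercuspidal support preserves $R_{\el}(G)$. Each discrete series
$\pi$ lies in $R_{\el}(G)$, and $\ang{\Theta,\pi}$ is the coefficient
of $\pi$ in $\Theta$ for $\Theta\in R_{\el}(G)$.
\item[(T4)] For $G$ adjoint, $R_{\el}(G)$ is the sum of the spaces
$\Tr_sR^{\st}_{\el}(H_s)$ with $s$ isolated. Moreover $R^{\st}(G)$ is
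the sum of $R^{\st}_{\el}(G)$ and the spaces $i_PR^{\st}(M)$ with
$P\ne G$.
\item[(T5)] For $G$ adjoint, $s$ and $s'$ isolated, and $\Sigma$,
$\Sigma'$ stable,
\[
\ang{\Tr_s\Sigma,\Tr_{s'}\Sigma'}
=[Z(\hat H_s):Z(\hat G)]\sum_g\ang{\Sigma,g\Sigma'},
\]
where $g$ runs over
$\hat H_s\backslash\{g\in\hat G\mid gs'g^{-1}\in sZ(\hat G)\}$.
\end{itemize}

The last formula is the dual form of Arthur's isometry. It follows from
\eqref{eqn:transfer} by Fourier analysis on the set of conjugacy
classes within an elliptic stable class. That set is a torsor under the
dual of $\hat T_\gamma^\Gamma/Z(\hat G)$, where $T_\gamma$ is the
centralizer of $\gamma$ and $\Gamma$ is the Galois group.

\subsection{statement of the theorems}

\begin{theorem}[stable characters]\label{thm:A}
Let $G$ be any split connected reductive group over $F$.
\begin{enumerate}
\item For each parameter $\phi$, there is an element
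$S_\phi\in R^{\st}(G)\cap R_u(G)$ with $r_BS_\phi=\beta_\phi$.
\item For $\Sigma\in R^{\st}(G)$, the unramified part of $r_B\Sigma$ is
a linear combination of the $\beta_\phi$. If it is zero, then $\Sigma$
has no unipotent constituent.
\end{enumerate}
\end{theorem}

It follows that $S_\phi$ is unique, and that the unipotent part of a
stable virtual character is a combination of the $S_\phi$. By
uniqueness, $S_\phi$ is compatible with isomorphisms, with pullback as
in (U2), and with twisting by $\chi_z$. Also
\begin{equation}\label{eqn:induce}
S^G_\phi=i_PS^M_\phi\quad\text{if $\phi$ lies in $\hat M$}.
\end{equation}
Indeed, computing $\beta_\phi$ on the fixed points of $Z(\hat M)^0$
gives the expression for $r_Bi_PS_\phi^M$ in the geometric lemma.

\begin{theorem}[character identities]\label{thm:B}
Assume that $G$ has connected center. There is a unique basis
$\{\pi(\phi,\rho)\}$ of $R_u(G)$, indexed by the conjugacy classes of
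pairs $(\phi,\rho)$, such that \eqref{eqn:star} holds for every $\phi$
and every semisimple $s\in Z_\phi$. It has the following properties.
\begin{enumerate}
\item The $\pi(\phi,\rho)$ with $\phi$ tempered are exactly the
irreducible tempered unipotent characters. The others are characters of
standard representations.
\item The $\pi(\phi,\rho)$ with $(\phi,\rho)$ cuspidal are exactly the
irreducible supercuspidal unipotent characters. The others lie in
$R'_u(G)$.
\item If $\Sigma\in R^{\st}(H_s)$ has no unipotent constituent, then
neither has $\Tr_s\Sigma$.
\item If $\rho$ occurs in $H_*(\cB^\phi)$, then $\pi(\phi,\rho)$ is the
standard representation of Kazhdan and Lusztig.
\item For tempered $\phi$, the representation $\pi(\phi,\rho)$ is
square-integrable modulo the center if and only if $\phi$ is discrete.
Its formal degree is then $\dim\rho$ times that of $\pi(\phi,1)$.
\end{enumerate}
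\end{theorem}

Uniqueness is Fourier inversion on $A_\phi$. With (T1), it shows that
the labelling is compatible with isomorphisms and that
$\pi(z\phi,\rho)=\chi_z\pi(\phi,\rho)$. The proofs of both theorems are
completed in Section \ref{sec:end}.

\subsection{reduction to simple adjoint groups}

\begin{lemma}\label{lemma:reduce}
Suppose that both theorems hold for the simple factors of $G_{\ad}$,
and that Theorem \ref{thm:A} holds for groups with smaller derived
group than $G$. Then Theorem \ref{thm:A} holds for $G$, and so does
Theorem \ref{thm:B} if the center is connected.
\end{lemma}

\begin{proof}
The statements pass to products by taking tensor products, so they hold
for $G_{\ad}$.

Suppose that the center $Z$ is connected, so that
$G(F)/Z(F)=G_{\ad}(F)$. Stability, $r_B$, and transfer respect the
decomposition by characters of $Z(F)$. A ramified character contributes
no unipotent representations. An unramified one can be made trivial by
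twisting by some $\chi_z$. Dually, $\hat G$ is the product of
$Z(\hat G)^0$ and the dual group of $G_{\ad}$, so that $\phi$ and $s$
can be moved into the latter by central elements. Both theorems follow.

In general, embed $G$ in $\tilde G=(G\times T)/Z$, whose center
$\tilde Z$ is connected. Each $\phi$ lifts to a parameter $\tilde\phi$
for $\tilde G$, and the restriction of $S_{\tilde\phi}$ proves (1). For
(2), we may assume that $\Sigma$ has a central character. Extend it to
$\tilde Z(F)$, extend $\Sigma$ accordingly to $\tilde Z(F)G(F)$, and
then extend by zero to $\tilde G(F)$. The subgroup $\tilde Z(F)G(F)$ is
normal of finite index and is closed under stable conjugacy. So the
result $\tilde\Sigma$ is stable, and it is a multiple of an induced
virtual character. By Casselman's formula \cite{Cas}, $r_B\tilde\Sigma$
is obtained from $r_B\Sigma$ in the same way. In particular, each
character in $r_B\tilde\Sigma$ restricts to one that occurs in
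$r_B\Sigma$.

A character of $\tilde T(F)$ that is unramified on $T(F)$ is the
product of an unramified character and a character $\eta$ of
$\tilde T(F)/T(F)=\tilde G(F)/G(F)$. Applying (2) to the twists
$\eta\tilde\Sigma$ gives the first assertion for $\Sigma$. If
$r_B\Sigma$ has no unramified part, then no twist $\eta\tilde\Sigma$
has a unipotent constituent. By (U2), neither has $\Sigma$.
\end{proof}

\begin{lemma}\label{lemma:norm}
Let $H$ be semisimple, and suppose that both theorems hold for
$H_{\ad}$ and that Theorem \ref{thm:A} holds for $H$. Then the $S_\phi$
with $\phi$ discrete span $R^{\st}_{\el}(H)\cap R_u(H)$, and
\[
\ang{S_\phi,S_{\phi'}}=\#\{h\in\hat H/Z(\hat H)\mid h\phi'=\phi\}.
\]
\end{lemma}

\begin{proof}
For discrete $\phi$, the character $S_\phi$ is the pullback of
$S_{\tilde\phi}$ from $H_{\ad}$, for any lift $\tilde\phi$. So it is a
sum of discrete series. The other $S_\phi$ are induced, by
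\eqref{eqn:induce}. The first assertion now follows from (T3).

For $H_{\ad}$, the formula says that $\sum(\dim\rho)^2=|A_\phi|$. In
general, Frobenius reciprocity gives
$\ang{S_\phi,S_{\phi'}}=\sum_\eta\ang{S_{\tilde\phi},\eta S_{\tilde\phi'}}$,
where $\eta$ runs over the characters of $H_{\ad}(F)$ that are trivial
on the image of $H(F)$. If $\eta$ is ramified on the maximal torus,
then $\eta S_{\tilde\phi'}$ has no unipotent constituent, by Theorem
\ref{thm:A}(2). The other $\eta$ are the $\chi_z$ with $z$ in the
kernel of $\widehat{H_{\ad}}\to\hat H$, and
$\chi_zS_{\tilde\phi'}=S_{z\tilde\phi'}$. Summing over $z$ gives the
formula.
\end{proof}

Both theorems are clear for tori. \emph{From now on $G$ has connected
center and is not a torus, and we assume both theorems for all groups
whose derived group has smaller dimension.} This covers the proper Levi
subgroups of $G$ and the groups $H_s$ with $s$ noncentral. For
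noncentral semisimple $s\in Z_\phi$, we may therefore define
\[
e_{\phi,s}=\Tr_sS_\phi^{H_s}.
\]

\section{Jacquet modules and graded Hecke algebras}\label{sec:hecke}

In this section, we define $\pi(\phi,\rho)$ for the pairs that are not
cuspidal, and we compute $\pr e_{\phi,s}$.

\subsection{Jacquet modules of a transfer}

\begin{lemma}\label{lemma:jacquet}
Let $s$ be noncentral and $P\ne G$. Then
\[
r_Pe_{\phi,s}=\int_{\cP^{\phi,s}}\
\sum_{\rho\in\Irr A_{\phi_Q}}\tr\rho(s_Q)\,\pi^M(\phi_Q,\rho)\,dQ.
\]
If $\Sigma\in R^{\st}(H_s)$ has no unipotent constituent, then
$\pr\Tr_s\Sigma=0$.
\end{lemma}

\begin{proof}
In the notation of (T2), let $\cP_i\subset\cP^s$ be the orbit of $Q_i$.
It is a partial flag variety of $\hat H_s$. We claim that
\[
r_{P_i}S_\phi^{H_s}=\int_{\cP_i^\phi}S_{\phi_Q}\,dQ.
\]
Both sides are stable and unipotent. Both have Jacquet module
$\beta^{H_s}_\phi$ on $T$, by Fubini's theorem for the map from the
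full flag variety of $\hat H_s$ to $\cP_i$. So the claim follows from
Theorem \ref{thm:A}(2) for the Levi factor of $P_i$. Now apply (T2),
and then \eqref{eqn:star} for $M$.

If $\Sigma$ has no unipotent constituent, then by (U1), (T2), and
Theorem \ref{thm:B}(3) for $M$, neither has $r_P\Tr_s\Sigma$. Thus all
proper Jacquet modules of $\pr\Tr_s\Sigma$ vanish. It is then zero by
Corollary \ref{cor:inject} below, whose proof uses only the first
assertion.
\end{proof}

\subsection{weights determine virtual modules}

A graded Hecke algebra is generated by a finite Weyl group $\bW$ and
the polynomial functions on a real vector space $\mathfrak a$ on which
$\bW$ acts. For a simple reflection $w_\alpha$ and a linear function
$\xi$, the relation is
\begin{equation}\label{eqn:cross}
\xi\,w_\alpha-w_\alpha\,w_\alpha(\xi)=k_\alpha\,\xi(\alpha^\vee).
\end{equation}
Our parameters $k_\alpha$ are real and nonzero. All modules are finite
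dimensional, with weights in $\mathfrak a$. The rank-one principal
series at $\nu$ is reducible exactly when $\alpha(\nu)=\pm k_\alpha$,
and it then has a one-dimensional subquotient of weight $\nu$. We call
these the \emph{reducibility hyperplanes}. Replacing $w_\alpha$ by
$-w_\alpha$ on a conjugacy class of reflections changes the sign of
$k_\alpha$. So the simple reflections and their reducibility
hyperplanes determine the algebra, up to an isomorphism that is the
identity on polynomials.

The next lemma is a variant of a theorem of Evens and Mirkovi\'c
\cite{EM}.

\begin{lemma}\label{lemma:weights}
A virtual module whose weight multiplicities all vanish is zero.
\end{lemma}

\begin{proof}
We may assume that the roots span and that $k_\alpha>0$. We argue by
induction on the rank. The Langlands classification \cite{Evens,KR}
attaches to a simple module a parabolic subalgebra, a simple tempered
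module $\delta$ of its semisimple part, and a point $\nu$ of the
corresponding face of a Weyl chamber. Let $\mu_+$ denote the point of
the closed chamber nearest to $\mu$. Every weight $\mu$ of the simple
module satisfies $|\mu_+|\le|\nu|$. Those with equality have
$\mu_+=\nu$, and they are the weights of $\delta$ shifted by $\nu$,
with the same multiplicities.

Among the constituents of our virtual module, choose $\nu$ of maximal
length. If $\nu\ne0$, the weights with $\mu_+=\nu$ give a nontrivial
relation among the weight multiplicities of the modules $\delta$, in
smaller rank. This is impossible, so every constituent is tempered.

The same argument applies after twisting by the automorphism
$w_\alpha\mapsto-w_\alpha$, $\xi\mapsto-\xi$. So the weights of each
constituent lie both in the cone that defines temperedness and in its
negative, and they are zero. There is only one simple module with
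weight $0$, because the principal series at $0$ is irreducible when all
$k_\alpha\ne0$ \cite{KR}. Its coefficient must vanish.
\end{proof}

\subsection{the geometric algebra}

Fix a standard parabolic subgroup $P\ne G$, with Levi factor $M$, and a
unitary unipotent supercuspidal representation $\tau$ of $M(F)$. By
induction, $\tau=\pi^M(\phi_0,\rho_0)$ for a tempered cuspidal pair.
Let $x_0$ and $N_0$ be attached to $\phi_0$, and put
\[
\bG=Z_{\hat G}(x_0),\quad \bL=Z_{\hat M}(x_0),\quad
\bW=N_{\bG}(\bL)/\bL,\quad
\mathfrak a=X_*(Z(\hat M)^0)\otimes\mathbb{R}.
\]
Then $\bL$ is a Levi subgroup of $\bG$, with $Z(\bL)^0=Z(\hat M)^0$.
The group $\bW$ fixes the cuspidal pair $(N_0,\rho_0)$ and acts on
$\mathfrak a$ as a Weyl group \cite[Theorem~9.2]{Lus84}. For
$\nu\in\mathfrak a$, put
\[
\tau_\nu=\chi_{\exp\nu}\,\tau=\pi^M(\exp(\nu)\phi_0,\rho_0).
\]

To $(\bG,\hat P\cap\bG,N_0,\rho_0)$ Lusztig attaches a graded Hecke
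algebra on $\mathfrak a$, with Weyl group $\bW$ and nonzero parameters.
The parameter of a root is determined by the corresponding Levi
subgroup of relative rank one. Let $\HH$ be this algebra, with its
central variable specialized to $-\frac12\log q$. For each parameter
$\phi$ with $x_c=x_0$, he constructs a standard module
\[
E_\phi=\bigoplus_{\rho\in\Irr A_\phi}\rho\otimes E(\phi,\rho)
\]
for $A_\phi\times\HH$, with the following properties
\cite{Lus88}, \cite[\S\S8,10]{Lus95a}, \cite[\S3]{AMS}.

\begin{itemize}
\item[(L1)] The trace of a semisimple $s\in Z_\phi$ on the generalized
weight space $E_\phi(\nu)$ is the integral of $\tr\rho_0(s_Q)$ over the
set of $Q\in\cP^{\phi,s}$ for which $\phi_Q$ is conjugate to
$\exp(\nu)\phi_0$.
\item[(L2)] $E(\phi,\rho)\ne0$ exactly when the cuspidal support of
$(\phi,\rho)$ is $\bG$-conjugate to $(\bL,N_0,\rho_0)$. The nonzero
modules, taken up to $\bG$-conjugacy of $(\phi,\rho)$, form a basis of
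the Grothendieck group of $\HH$. They are simple when $\phi$ is
tempered.
\end{itemize}

We explain the form given to (L1). The $Q$ that contain $x_0$, and for
which $(x_0)_Q$ is conjugate to $x_0$ in $\hat M$, form the single
orbit $\bG/(\hat P\cap\bG)$. The module $E_\phi$ is the homology of a
subvariety of this orbit, with coefficients in the local system defined
by $\rho_0$. This homology vanishes in odd degrees, and $E_\phi(\nu)$
is the contribution of the part where $\phi_Q$ is conjugate to
$\exp(\nu)\phi_0$. So (L1) is the Lefschetz formula for $s$.

Write $[\Theta:\tau_\nu]$ for the coefficient of $\tau_\nu$ in
$r_P\Theta$. Lemma \ref{lemma:jacquet}, Theorem \ref{thm:B}(2) for $M$,
and (L1) give
\begin{equation}\label{eqn:weights}
[e_{\phi,s}:\tau_\nu]=\tr(s\mid E_\phi(\nu))
\end{equation}
for noncentral $s$, when $x_c=x_0$. The left-hand side is zero when
$x_c$ is not conjugate to $x_0$.

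For $M=T$ we also have the standard representations $X(\phi,\rho)$ of
Kazhdan and Lusztig \cite{KL}, \cite[Ch.~8]{CG}. We set
$X(\phi,\rho)=0$ if $\rho$ does not occur in $H_*(\cB^\phi)$, and we
normalize so that regular $N$ gives the twists of the Steinberg
representation. Their weights are given, for all semisimple
$s\in Z_\phi$, by
\begin{equation}\label{eqn:KL}
\sum_\rho\tr\rho(s)\,r_BX(\phi,\rho)
=\int_{\cB^{\phi,s}}\chi_{\sigma_Q}\,dQ.
\end{equation}

\subsection{the $p$-adic algebra}

Let $\mathcal R_\tau$ be the category of representations of $G(F)$ of
finite length whose subquotients have supercuspidal supports among the
$(M,\tau_\nu)$. We use the following theorem of Solleveld
\cite[Theorem~B]{Sol22}. The category $\mathcal R_\tau$ is equivalent
to the category of modules over a twisted crossed product of a graded
Hecke algebra $\HH_\tau$ on $\mathfrak a$ with a finite group
$\mathfrak R$. The stabilizer $W_\tau$ of $\tau$ in $N_G(M)/M$ is the
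semidirect product of the Weyl group of $\HH_\tau$ and $\mathfrak R$.
The equivalence commutes with parabolic induction and restriction. We
normalize it so that the weight $\nu$ has multiplicity
$[\pi:\tau_\nu]$.

For a root $\alpha$ of the center of $M$, let $M_\alpha\supset M$ be
the corresponding Levi subgroup of relative rank one. The roots and
reducibility hyperplanes of $\HH_\tau$ record the points $\nu$, not
central for $M_\alpha$, at which the representation of $M_\alpha(F)$
induced from $\tau_\nu$ is reducible.

\begin{proposition}\label{prop:match}
The group $\mathfrak R$ is trivial, and there is an isomorphism
$\HH_\tau\simeq\HH$ that is the identity on polynomials.
\end{proposition}

\begin{proof}
The labelling for $M$ is compatible with automorphisms. So $W_\tau$ is
the stabilizer of the class of $(\phi_0,\rho_0)$ in
$N_{\hat G}(\hat M)/\hat M$. An element of this stabilizer has a
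representative that fixes $x_0$, and so it lies in $\bW$. Conversely,
$\bW$ fixes the class. Hence $W_\tau=\bW$.

Let $w_\alpha\in\bW$ be a reflection, and let $\nu$ lie on one of its
reducibility hyperplanes for $\HH$. It is enough to show that the
representation of $M_\alpha(F)$ induced from $\tau_\nu$ is reducible.
For then the Weyl group of $\HH_\tau$ contains every reflection of
$W_\tau$, and the two algebras have the same reducibility hyperplanes.
They have the same simple reflections, since both sets are determined
by $P$.

We may replace $G$ by $M_\alpha$. Suppose that $i_P\tau_\nu$ is
irreducible. It is then the only irreducible representation with its
supercuspidal support, and its Jacquet module is
$\tau_\nu+\tau_{w_\alpha\nu}$. Therefore
$[\Theta:\tau_\nu]=[\Theta:\tau_{w_\alpha\nu}]$ for every
$\Theta\in R(G)$. By \eqref{eqn:weights}, the virtual character
\[
E_\phi(\nu)-E_\phi(w_\alpha\nu)
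\]
of $A_\phi$ vanishes away from the identity. So it is a multiple of the
regular character. If $M\ne T$, it does not contain the trivial
character, by (L2), and so it is zero. If $M=T$, it is zero by
\eqref{eqn:KL} with $s=1$.

This holds for every $\phi$. By (L2), the weights $\nu$ and
$w_\alpha\nu$ have the same multiplicity in every $\HH$-module. But
$\HH$ has a one-dimensional module of weight $\nu\ne w_\alpha\nu$. This
is a contradiction.
\end{proof}

\begin{corollary}\label{cor:inject}
An element $\Theta$ of $R'_u(G)$ is determined by the numbers
$[\Theta:\tau_\nu]$, where $(M,\tau)$ runs over representatives of the
conjugacy classes of pairs as above, and $\nu$ runs over $\mathfrak a$.
\end{corollary}

\begin{proof}
The space $R'_u(G)$ is the direct sum of the complexified Grothendieck
groups of the $\mathcal R_\tau$. Apply the proposition and Lemma
\ref{lemma:weights}.
\end{proof}

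Let $(\phi,\rho)$ be a pair that is not cuspidal. Its cuspidal support
determines one conjugacy class of pairs $(M,\tau)$. We \emph{define}
$\pi(\phi,\rho)$ to be the character of the object of $\mathcal R_\tau$
that corresponds to $E(\phi,\rho)$.

\begin{proposition}\label{prop:pr}
These $\pi(\phi,\rho)$ form a basis of $R'_u(G)$. They are irreducible
for tempered $\phi$, and they equal $X(\phi,\rho)$ when $M=T$. For
noncentral $s$,
\[
\pr e_{\phi,s}=\sum_{(\phi,\rho)\ \mathrm{not\ cuspidal}}
\tr\rho(s)\,\pi(\phi,\rho),
\]
where the sum is over $\rho\in\Irr A_\phi$.
\end{proposition}

\begin{proof}
The first two assertions are (L2). The others follow from Corollary
\ref{cor:inject}, by comparing (L1) with \eqref{eqn:KL} and
\eqref{eqn:weights}.
\end{proof}

\section{Elliptic characters}\label{sec:elliptic}

By Lemma \ref{lemma:reduce}, we may and do assume from now on that $G$
is simple and adjoint. In this section, we construct $S_\phi$ and prove
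\eqref{eqn:star} up to the identification of one unit vector for each
cuspidal pair.

Call $(\phi,s)$ \emph{elliptic} if its centralizer in $\hat G$ is
finite. This means that $s$ is isolated and that $\phi$ is discrete for
$H_s$. Then $x$ is isolated and $\phi$ is tempered. If $\phi$ is
discrete for $G$, every $(\phi,s)$ is elliptic.

\subsection{the stable characters}

Suppose first that $(\phi,s)$ is not elliptic, with $s$ noncentral.
Then it lies in a proper Levi subgroup $\hat M$, and no $(\phi,\rho)$
is cuspidal. By (T1) and \eqref{eqn:induce}, we have
$e_{\phi,s}=i_Pe^M_{\phi,s}\in R'_u(G)$. So Proposition \ref{prop:pr}
gives
\begin{equation}\label{eqn:identity}
e_{\phi,s}=\sum_\rho\tr\rho(s)\,\pi(\phi,\rho).
\end{equation}
If $\phi$ lies in a proper Levi subgroup $\hat M$, define
$S_\phi=e_{\phi,1}=i_PS_\phi^M$. This is stable. It equals $e_{\phi,z}$
for generic $z\in Z(\hat M)^0$, so it satisfies \eqref{eqn:identity}
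with $s=1$.

If $\phi$ is discrete, then $A_\phi=Z_\phi/Z(\hat G)$, and
$\pi(\phi,1)=X(\phi,1)$ is square-integrable \cite{KL}. Define
\begin{equation}\label{eqn:S}
S_\phi=e_{\phi,1}
=|A_\phi|\,\pi(\phi,1)-\sum_{1\ne s\in A_\phi}e_{\phi,s}\ \in R_{\el}(G).
\end{equation}
The formula of Proposition \ref{prop:pr} now holds for $s=1$ as well,
because the sum of $\tr\rho(s)$ over $A_\phi$ is zero for $\rho\ne1$.

\begin{lemma}\label{lemma:stable}
For discrete $\phi$, the virtual character $S_\phi$ is stable. For all
elliptic pairs,
\begin{equation}\label{eqn:orth}
\ang{e_{\phi,s},e_{\phi',s'}}
=\#\{g\in\hat G/Z(\hat G)\mid g\phi'=\phi,\ gs'g^{-1}\in sZ(\hat G)\}.
\end{equation}
\end{lemma}

\begin{proof}
For noncentral $s$ and $s'$, the formula follows from (T5) and Lemma
\ref{lemma:norm}. For discrete $\phi$ and any elliptic $(\phi',s')$,
Proposition \ref{prop:pr} and (T3) give
\begin{equation}\label{eqn:generic}
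\ang{e_{\phi',s'},\pi(\phi,1)}=
\begin{cases}1,&\text{if $\phi'$ is conjugate to $\phi$};\\
0,&\text{otherwise}.\end{cases}
\end{equation}

By (T4) and (T5), stability follows if $S_\phi$ is orthogonal to
$\Tr_{s'}\Sigma$ for all noncentral isolated $s'$ and all
$\Sigma\in R^{\st}_{\el}(H_{s'})$. By Lemma \ref{lemma:norm}, there are
two cases. If $\Sigma$ has no unipotent constituent, then
$\Tr_{s'}\Sigma$ is orthogonal to every term of \eqref{eqn:S}, by Lemma
\ref{lemma:jacquet} and (T5). If $\Sigma=S_{\phi'}$, the same is true
unless $\phi'$ is conjugate to $\phi$ in $\hat G$. In that case the
first term of \eqref{eqn:S} contributes $|A_\phi|$ by
\eqref{eqn:generic}, and the sum contributes $|A_\phi|$ by
\eqref{eqn:orth}. This proves stability, and \eqref{eqn:orth} when one
of $s,s'$ is central. Finally,
$\ang{S_{\phi'},S_\phi}=|A_\phi|\ang{S_{\phi'},\pi(\phi,1)}$, which is
given by \eqref{eqn:generic}.
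\end{proof}

\subsection{comparison of norms}

For discrete $\phi$ and $\rho\in\Irr A_\phi$, put
\[
v_{\phi,\rho}=\frac1{|A_\phi|}\sum_{s\in A_\phi}
\overline{\tr\rho(s)}\,e_{\phi,s},
\qquad\text{so that}\qquad
e_{\phi,s}=\sum_\rho\tr\rho(s)\,v_{\phi,\rho}.
\]
By \eqref{eqn:orth}, the $v_{\phi,\rho}$ are orthonormal. By
Proposition \ref{prop:pr}, $\pr v_{\phi,\rho}$ is zero for a cuspidal
pair and is $\pi(\phi,\rho)$ otherwise.

We need one more known formula. Let $\phi$ be tempered with $x$
isolated, and suppose that $Z_\phi^0$ is a torus, with Lie algebra
$\mathfrak t_\phi$. For pairs that are not cuspidal,
\begin{equation}\label{eqn:EP}
\ang{\pi(\phi,\rho),\pi(\phi,\rho')}
=\frac1{|A_\phi|}\sum_{a\in A_\phi}
\tr\rho(a)\,\overline{\tr\rho'(a)}\,\det(1-a\mid\mathfrak t_\phi).
\end{equation}
Indeed, the left-hand side is the Euler-Poincar\'e pairing \cite{SS},
which can be computed in $\mathcal R_\tau$. By the Koszul resolution
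for $\HH$, it is the elliptic pairing of the restrictions of the
modules $E(\phi,\rho)$ to $\bW$. Up to the sign character, these
restrictions are the isotypic parts of the homology of generalized
Springer fibers. Their elliptic pairing is the right-hand side, which
vanishes when the cuspidal supports differ. This is due to Reeder
\cite{Ree01} for $M=T$, and to Waldspurger \cite{Wal07} in general; see
also \cite[\S11]{ACR}.

\begin{proposition}\label{prop:noncusp}
If $\phi$ is not discrete, then \eqref{eqn:identity} holds for all $s$.
If $\phi$ is discrete and $(\phi,\rho)$ is not cuspidal, then
$v_{\phi,\rho}=\pi(\phi,\rho)$.
\end{proposition}

\begin{proof}
By (T3), $\pr$ is an orthogonal projection on $R_{\el}(G)$. So it fixes
every vector whose norm it preserves. For discrete $\phi$, both
$v_{\phi,\rho}$ and $\pi(\phi,\rho)$ have norm $1$, by \eqref{eqn:EP}.

For $\phi$ not discrete, only elliptic pairs $(\phi,s)$ remain. The
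centralizer of $s$ in the reductive group $Z_\phi$ is then finite. So
$Z_\phi^0$ is a torus, on which $1-s$ is an isogeny. Hence
\eqref{eqn:orth} gives
\[
\|e_{\phi,s}\|^2=|Z_{A_\phi}(s)|\,\det(1-s\mid\mathfrak t_\phi).
\]
By \eqref{eqn:EP} and the orthogonality of characters, this is also the
squared norm of
$\pr e_{\phi,s}=\sum_\rho\tr\rho(s)\pi(\phi,\rho)$.
\end{proof}

\begin{corollary}\label{cor:complement}
The orthogonal complement in $R_{\el}(G)$ of the $e_{\phi,s}$, with
$(\phi,s)$ elliptic, is spanned by elements $\Tr_s\Sigma$ for which $s$
is isolated, $\Sigma\in R^{\st}_{\el}(H_s)$, and $r_B\Sigma$ contains
no unramified character.
\end{corollary}

\begin{proof}
By (T4) and (T5), the complement is spanned by the $\Tr_s\Sigma$ with
$\Sigma$ orthogonal to all $S_\phi^{H_s}$. For noncentral $s$, such a
$\Sigma$ has no unipotent constituent, by Lemma \ref{lemma:norm}. For
$s=1$, it is orthogonal to every $e_{\phi,s'}$, hence to $R'_u(G)$ by
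the proposition. So $\pr\Sigma=0$.
\end{proof}

\subsection{disjointness}\label{sec:disjoint}

\begin{lemma}\label{lemma:disjoint}
If $\phi$ and $\phi'$ are discrete and not conjugate, then $S_\phi$ and
$S_{\phi'}$ have no common constituent.
\end{lemma}

\begin{proof}
Fix an isomorphism $\C\simeq\overline{\mathbb{Q}}_\ell$. Fargues and
Scholze \cite{FS} attach a semisimple $L$-parameter to each irreducible
representation. Their construction is compatible with parabolic
induction and with class field theory. So the parameter depends only on
the supercuspidal support, and that of $\pi(\phi,1)$ determines
$\sigma$, hence $\phi$. We show that all constituents of $S_\phi$ have
the same parameter as $\pi(\phi,1)$.

Let $V$ be a representation of $\hat G/Z(\hat G)$. For $\gamma$
strongly regular elliptic, put
\[
(T_V\Theta)(\gamma)=\sum_{\lambda\in X_*(T_\gamma)}
\dim V(\lambda)\,\Theta(\gamma_\lambda).
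\]
Here $\gamma_\lambda\in G(F)$ is the stable conjugate of $\gamma$ whose
invariant is the image of $\lambda$ in
$X_*(T_\gamma)_\Gamma=H^1(F,T_\gamma)$. Let $\pi$ be irreducible. By
\cite[Theorem~6.5.2]{HKW} with $b=1$, the function $T_V\pi$ is the
restriction to the elliptic set of a virtual representation of finite
length. That representation is obtained from $\pi$ by the Hecke
operator attached to $V$. Hecke operators commute with excursion
operators \cite[Ch.~IX]{FS}, so its constituents all have the parameter
of $\pi$.

Decompose the functions on an elliptic stable class according to the
characters $\kappa\in\hat T_\gamma^\Gamma/Z(\hat G)$. Then $T_V$ acts
on the $\kappa$-component by $\tr(\kappa\mid V)$. Each $\kappa$ is
isolated, and there are finitely many isolated conjugacy classes. So
some linear combination of the $T_V$ is the operator that averages over
stable classes. By \eqref{eqn:S}, this operator sends $\pi(\phi,1)$ to
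$S_\phi/|A_\phi|$. Thus $S_\phi$ agrees on the elliptic set with a
virtual character whose constituents have the parameter of
$\pi(\phi,1)$. By (T3), the part of $S_\phi$ with other parameters has
norm zero, and so it vanishes.
\end{proof}

\section{Shintani descent}\label{sec:shintani}

We do not yet know that $v_{\phi,\rho}$ is unipotent when $(\phi,\rho)$
is cuspidal. This section proves an identity (Theorem
\ref{thm:descent}) that ties these vectors to the unipotent
supercuspidals.

\subsection{Frobenius eigenvalues and formal degrees}

Let $\breve F$ be the completed maximal unramified extension of $F$,
with Frobenius $\Fr$. Fix $k\ge1$, and let $E\subset\breve F$ be the
extension of degree $k$. Let $c$ run over the faces of the fundamental
alcove. Each gives a parahoric subgroup $K_c$ containing the Iwahori
subgroup $I$, a split reductive quotient $\mathsf G_c$ over
$\mathbb{F}_q$, and a finite subgroup $W_c$ of the affine Weyl group
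$W_{\mathrm{aff}}$. We write $K_c(E)$, $K_c(\breve F)$, and $I(E)$ for
the corresponding groups over the extensions.

Shintani's correspondence is
\begin{equation}\label{eqn:shintani}
\delta=g^{-1}\Fr(g)\ \longmapsto\ \gamma=\Fr^k(g)\,g^{-1},
\qquad g\in K_c(\breve F).
\end{equation}
By Lang's theorem, it is a bijection from the $\Fr$-conjugacy classes
of $K_c(E)$ to the conjugacy classes of $K_c$. It preserves the
measures induced by the Haar measures of volume $1$. These facts hold
for every connected algebraic group over $\mathbb{F}_q$, and they pass
to the limit over the congruence quotients of $K_c(\breve F)$.

For $\cE\in\Irr W_c$, let $\tilde\chi_\cE$ be the corresponding
principal series character of $\mathsf G_c(\mathbb{F}_{q^k})$, extended
so that $\Fr$ acts trivially on the Borel-fixed vectors. Let
$R_\cE=|W_c|^{-1}\sum_w\cE(w)R_w$, where the $R_w$ are the unipotent
Deligne-Lusztig characters of $\mathsf G_c(\mathbb{F}_q)$. The theorem
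of Asai and Digne-Michel \cite[III.2.3]{DM} states that, under
\eqref{eqn:shintani},
\begin{equation}\label{eqn:DM}
\tilde\chi_\cE(\delta\Fr)
=\sum_\xi\ang{R_\cE,\xi}\,\lambda_\xi^k\,\xi(\gamma).
\end{equation}
The sum is over the unipotent characters $\xi$. The Frobenius
eigenvalue $\lambda_\xi$ is a root of unity independent of $k$. It is
constant on Harish-Chandra series, equal there to its value on the
cuspidal support \cite[\S4.2]{GM}. By (U1), each irreducible unipotent
representation $\pi$ of $G(F)$ thus has a well-defined eigenvalue
$\lambda_\pi$. It is $1$ if $\pi^I\ne0$.

For $\Theta\in R(G)$, let $(\Theta,\xi)_{K_c}$ be the average of
$\Theta\bar\xi$ over $K_c$. Define
\[
\ell_k(\Theta)=\sum_c\frac{(-1)^{\dim c}}{\vol K_c}
\Bigl(\Theta,\ \sum_\xi\lambda_\xi^k\,\xi(1)\,\xi\Bigr)_{K_c},
\qquad
\Phi_k=\sum_\pi\lambda_\pi^k\,d(\pi)\,\pi.
\]
The last sum is over the unipotent discrete series, and $d(\pi)$ is the
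formal degree.

\begin{lemma}\label{lemma:ell}
For $\Theta\in R_{\el}(G)$, we have
$\ell_k(\Theta)=|Z(\hat G)|\,\ang{\Theta,\Phi_k}$.
\end{lemma}

\begin{proof}
Let $\pi$ be irreducible and tempered. If $\pi$ is not unipotent, then
$\ell_k(\pi)=0$. Otherwise,
\[
\ell_k(\pi)=\lambda_\pi^{-k}\sum_c(-1)^{\dim c}\,
\frac{\dim\pi^{K_c^+}}{\vol K_c}.
\]
The sum is $|Z(\hat G)|$ times the value at $1$ of the Euler-Poincar\'e
function of $\pi$ \cite[III.4]{SS}, \cite{MS}. By the Plancherel
formula, that value is $d(\pi)$ if $\pi$ is square-integrable, and zero
if not. Now use (T3).
\end{proof}

\subsection{base change}\label{sec:bc}

For $\delta\in G(E)$, let
$\Nm\delta=\delta\,\Fr(\delta)\cdots\Fr^{k-1}(\delta)$. Suppose that
$\gamma=g(\Nm\delta)g^{-1}$ is a strongly regular element of $G(F)$,
with $g\in G(\breve F)$. Then $g\delta\,\Fr(g)^{-1}$ lies in
$T_\gamma(\breve F)$. Its $\Fr$-conjugacy class is Kottwitz's invariant
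$\alpha(\gamma,\delta)\in X_*(T_\gamma)_\Gamma$.

The group $H_s$ is also a twisted endoscopic group for $G(E)\Fr$.
Kottwitz shows that the twisted transfer factor is
\[
\Delta(\gamma_H,\gamma)\,\ang{\alpha(\gamma,\delta),s}^\epsilon
\]
\cite[Theorem~A.6.2]{Kot10}. Here $s$ is carried to $\hat T_\gamma$ by
the isomorphism of tori that takes $\gamma_H$ to $\gamma$. The sign
$\epsilon=\pm1$ depends only on conventions, and we do not need its
value.

Let $s$ be isolated and $\Sigma\in R^{\st}_{\el}(H_s)$. By twisted
spectral transfer \cite[XI.4]{MW16}, the function $\tilde\Theta$
defined by
\begin{equation}\label{eqn:twisted}
D(\gamma)\,\tilde\Theta(\delta\Fr)=\sum_{\gamma_H}
\Delta(\gamma_H,\gamma)\,\ang{\alpha(\gamma,\delta),s}^\epsilon\,
D(\gamma_H)\,\Sigma(\gamma_H)
\end{equation}
is a finite linear combination $\sum a_\Pi\tilde\Pi$ of twisted
characters of irreducible $\Fr$-stable representations $\Pi$ of $G(E)$.
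Since $G$ is split, $\Fr$ acts trivially on the Iwahori-Hecke algebra
of $G(E)$. When $\Pi^{I(E)}\ne0$, we may therefore normalize
$\tilde\Pi$ so that $\Fr$ is the identity on $\Pi^{I(E)}$.

\begin{proposition}\label{prop:vanish}
If $\ell_k(\Tr_s\Sigma)\ne0$, then $r_B\Sigma$ contains an unramified
character $\chi_\sigma$ such that the compact part of
$\sigma^ks^\epsilon$ lies in $Z(\hat G)$.
\end{proposition}

\begin{proof}
Put $\Theta=\Tr_s\Sigma$, with $s\in\hat T$. There are three steps.

\emph{Descent.} For $\delta$ and $\gamma$ as in \eqref{eqn:shintani},
we have $\gamma=g(\Nm\delta)g^{-1}$ and $g\delta\,\Fr(g)^{-1}=1$. So
$\alpha(\gamma,\delta)$ is trivial, and
$\tilde\Theta(\delta\Fr)=\Theta(\gamma)$. The regular character of a
finite reductive group is a combination of Deligne-Lusztig characters,
which gives $\xi(1)=\sum_\cE R_\cE(1)\ang{R_\cE,\xi}$. With
\eqref{eqn:DM}, we obtain
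\[
\ell_k(\Theta)=\sum_c(-1)^{\dim c}\sum_\cE\frac{R_\cE(1)}{\vol K_c}\,
(\tilde\Theta,\tilde\chi_\cE)_{K_c(E)\Fr}.
\]
The average $(\tilde\Pi,\tilde\chi_\cE)$ is zero unless
$\Pi^{I(E)}\ne0$. In that case it is the multiplicity in $\Pi^{I(E)}$
of the simple module of the finite Hecke algebra of $W_c$ that deforms
$\cE$. Let $r$ be the rank of $G$. By the degree formula for $R_w$,
\[
\frac{R_w(1)}{\vol K_c}=h(w),\qquad\text{where}\quad
h(w)=\frac{(q-1)^r}{\vol I}\cdot\frac{\det w}{\det(q-w)}.
\]
The determinants refer to the linear part of $w$. So $h$ is independent
of $c$, and it is a class function on the finite Weyl group, pulled
back to $W_{\mathrm{aff}}$.

\emph{An Euler characteristic.} Let $\Pi$ be a subquotient of the
unramified principal series of $G(E)$ with parameter $y\in\hat T$.
Scale the parameter of the Hecke algebra to $1$ \cite[\S4.2]{Sol12}.
This deforms $\Pi^{I(E)}$ to a representation $Y_\Pi$ of
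$W_{\mathrm{aff}}$. The eigenvalues of the coroot lattice on $Y_\Pi$
are Weyl conjugates of the compact part $y_c$. The multiplicities for
the finite Hecke algebras are constant in the deformation. Hence
\[
\ell_k(\Theta)=\sum_{\Pi^{I(E)}\ne0}a_\Pi
\sum_c(-1)^{\dim c}\,\ang{Y_\Pi,h}_{W_c}.
\]
Write $h$ as a linear combination of characters of representations $U$
of the finite Weyl group. For each $U$, the inner sum is the Euler
characteristic of $H^*(W_{\mathrm{aff}},Y_\Pi\otimes U)$, computed on
the apartment. This cohomology vanishes unless the coroot lattice has a
trivial eigenvalue on $Y_\Pi$, that is, unless $y_c\in Z(\hat G)$. So
there is a $\Pi$ with $a_\Pi\ne0$ and $y_c$ central.

\emph{The split torus.} Take $\delta\in T(E)$ with $|\alpha(\delta)|<1$
for all positive roots $\alpha$, and $\gamma=\Nm\delta$. Then
$\alpha(\gamma,\delta)\in X_*(T)$ is the valuation of $\delta$. By
Casselman's formula \cite{Cas} and our normalization of $\Delta$, the
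right-hand side of \eqref{eqn:twisted} is
\[
\sum_w\chi_s^\epsilon(w\delta)\,(r_B\Sigma)(w\Nm\delta).
\]
Here $\chi_s$ is formed over $E$, and $w$ runs over the minimal coset
representatives for the Weyl group of $H_s$. The norm is surjective on
units. So the unramified characters of $T(E)$ in this sum have
parameters $w^{-1}(\sigma^ks^\epsilon)$, with $\chi_\sigma$ in
$r_B\Sigma$.

By the twisted form of Casselman's formula \cite{Rog}, the left-hand
side of \eqref{eqn:twisted} is the twisted character of the Jacquet
module. If $\Pi^{I(E)}\ne0$, then $\Pi^{I(E)}$ maps onto the Jacquet
module, so $\Fr$ acts trivially on it. The unramified part of the
left-hand side is therefore
\[
\sum_{\Pi^{I(E)}\ne0}a_\Pi\,r_B\Pi.
\]
These $r_B\Pi$ are linearly independent, by \cite{EM}, or by the case
$M=T$ of Corollary \ref{cor:inject}, which needs no induction
hypothesis. So $a_\Pi\ne0$ implies that $y$ is conjugate to some
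$\sigma^ks^\epsilon$ with $\chi_\sigma$ in $r_B\Sigma$. With the second
step, this proves the proposition.
\end{proof}

\subsection{the descent identity}

For discrete $\phi$, the element $x$ is central in $Z_\phi$. So it acts
on each $\rho$ by a root of unity $\rho(x)$. Put
$d_\phi=d(\pi(\phi,1))$.

\begin{theorem}\label{thm:descent}
For every root of unity $\zeta$,
\[
\sum_{\lambda_\pi=\zeta}d(\pi)\,\pi
=\sum_{\rho(x)^{-\epsilon}=\zeta}d_\phi\,\dim\rho\;v_{\phi,\rho}.
\]
On the left, $\pi$ runs over unipotent discrete series. On the right,
$(\phi,\rho)$ runs over conjugacy classes of pairs with $\phi$
discrete.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma:ell}, Proposition \ref{prop:vanish}, and Corollary
\ref{cor:complement}, the vector $\Phi_k$ is a combination of the
$e_{\phi,s}$ with $(\phi,s)$ elliptic. By \eqref{eqn:orth}, any two of
these are equal or orthogonal.

The unramified part of $r_BS_\phi^{H_s}$ is $\beta_\phi^{H_s}$. For
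$s=1$, this follows from Proposition \ref{prop:pr} and \eqref{eqn:KL}.
It involves only $\hat H_s$-conjugates of $\sigma$, whose compact part
is $x$. So by Proposition \ref{prop:vanish}, $e_{\phi,s}$ occurs in
$\Phi_k$ only if $s\in x^{-\epsilon k}Z(\hat G)$. Then $Z_\phi$
centralizes $s$, so $\phi$ is discrete. The coefficient is found by
pairing with $\pi(\phi,1)$. By \eqref{eqn:generic}, it is $d_\phi$,
since $\lambda_{\pi(\phi,1)}=1$. Thus
\[
\sum_\pi\lambda_\pi^k\,d(\pi)\,\pi
=\sum_\phi d_\phi\,e_{\phi,x^{-\epsilon k}}
=\sum_{(\phi,\rho)}\rho(x)^{-\epsilon k}\,d_\phi\,\dim\rho\;v_{\phi,\rho}.
\]
This holds for all $k\ge1$, and the functions $k\mapsto\zeta^k$ are
linearly independent.
\end{proof}

\section{The character identities}\label{sec:end}

\subsection{supercuspidal representations}

\begin{proposition}\label{prop:cusp}
The map $(\phi,\rho)\mapsto v_{\phi,\rho}$ is a bijection from the
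conjugacy classes of cuspidal pairs to the irreducible supercuspidal
unipotent characters.
\end{proposition}

\begin{proof}
Apply $1-\pr$ to Theorem \ref{thm:descent}. By Proposition
\ref{prop:noncusp}, we get
\begin{equation}\label{eqn:cusp}
\sum_{\substack{\pi\ \mathrm{supercuspidal}\\ \lambda_\pi=\zeta}}d(\pi)\,\pi
=\sum_{\substack{(\phi,\rho)\ \mathrm{cuspidal}\\ \rho(x)^{-\epsilon}=\zeta}}
d_\phi\,\dim\rho\;v_{\phi,\rho}.
\end{equation}
We claim that no two terms on the right have a common constituent.
Suppose that there is more than one term. By Lemma
\ref{lemma:table}(2), each $\phi$ that occurs then belongs to only one
cuspidal pair. Hence $\dim\rho\;v_{\phi,\rho}=S_\phi-\pr S_\phi$, and
the claim follows from Lemma \ref{lemma:disjoint}.

So there is no cancellation in \eqref{eqn:cusp}. Every $v_{\phi,\rho}$
with $(\phi,\rho)$ cuspidal is therefore a combination of unipotent
supercuspidals with nonnegative coefficients. These vectors are
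orthonormal, so their sets of constituents are nonempty and pairwise
disjoint. By Lemma \ref{lemma:table}(1), there are as many vectors as
unipotent supercuspidals. Thus each has a single constituent, and its
coefficient is $1$.
\end{proof}

\subsection{completion of the induction}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Put $\pi(\phi,\rho)=v_{\phi,\rho}$ for cuspidal pairs. By Propositions
\ref{prop:pr}, \ref{prop:noncusp}, and \ref{prop:cusp}, the
$\pi(\phi,\rho)$ form a basis of $R_u(G)$ that satisfies
\eqref{eqn:star}. They are irreducible for tempered $\phi$, and parts
(2) and (4) of Theorem \ref{thm:B} hold. Part (5) follows from Theorem
\ref{thm:descent}.

We prove part (1). For tempered $\phi$, each $e_{\phi,s}$ lies in
$R_{\el}(G)$ or is induced from a tempered virtual character. So
$\pi(\phi,\rho)$ is tempered. If $\phi$ is not tempered, let $\hat M$
be the centralizer of $x_r$. The groups $A_\phi$ for $G$ and $M$ are
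the same, and $e_{\phi,s}=i_Pe^M_{\phi,s}$. So
$\pi(\phi,\rho)=i_P\pi^M(\phi,\rho)$ is a standard character that is
not tempered. The standard characters are linearly independent, and
they include the irreducible tempered ones. So every tempered unipotent
character belongs to our basis, with $\phi$ tempered.

We prove part (3), for noncentral $s$. By Lemma \ref{lemma:jacquet}, a
unipotent constituent $\pi$ of $\Tr_s\Sigma$ is supercuspidal. Its
coefficient is $\ang{\Tr_s\Sigma,\pi}$. If $s$ is not isolated, this
is zero, because $\Tr_s\Sigma$ is induced. Otherwise it is zero by (T5)
and (T3), because $\pi$ is a combination of transfers of unipotent
virtual characters.

We turn to Theorem \ref{thm:A}. The character
$S_\phi=\sum\dim\rho\;\pi(\phi,\rho)$ is stable and unipotent, and
$r_BS_\phi=\beta_\phi$ by \eqref{eqn:KL}. By Corollary
\ref{cor:inject}, the map $r_B$ is injective on the span of the
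$S_\phi$, since the sums $\sum\dim\rho\;X(\phi,\rho)$ are linearly
independent. It remains to show that the unipotent part of a stable
$\Sigma$ lies in this span. We use (T4). For
$\Sigma\in i_PR^{\st}(M)$, it holds by induction. For
$\Sigma\in R^{\st}_{\el}(G)$, we may subtract a combination of the
$S_\phi$ and assume that $\Sigma$ is orthogonal to all of them. Then
$\Sigma$ is orthogonal to every $e_{\phi,s}$, hence to $R_u(G)$. By
(T3), its unipotent part is zero.
\end{proof}

\begin{remark}
The proof gives two further facts for discrete $\phi$. The Frobenius
eigenvalue of $\pi(\phi,\rho)$ is $\rho(x)^{-\epsilon}$. This is what
distinguishes, for instance, the four supercuspidal representations of
$E_8$ attached to the primitive fifth roots of unity. Also, all members
of a packet have the same Fargues-Scholze parameter, namely that of the
member $\pi(\phi,1)$ with Iwahori-fixed vectors.
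\end{remark}

\subsection{fundamental lemma}

Let $G$ again be any split group with connected center, and let
$H=H_s$. Let $W$ and $W_H$ be the Weyl groups. The centers of the two
Iwahori-Hecke algebras are $\C[\hat T]^W$ and $\C[\hat T]^{W_H}$. Let
$b$ be the inclusion of the first in the second.

\begin{corollary}\label{cor:fl}
Let $f$ and $f^H$ belong to the Iwahori-Hecke algebras of $G$ and $H$.
Then $f^H$ is a transfer of $f$ if and only if
\[
S^H_\phi(f^H)=\sum_\rho\tr\rho(s)\,X(\phi,\rho)(f)
\]
for every parameter $\phi$ of $H$. In that case $b(z)*f^H$ is a
transfer of $z*f$ for every $z\in\C[\hat T]^W$.
\end{corollary}

\begin{proof}
The stable orbital integrals of a function vanish if and only if all
stable virtual characters vanish on it \cite{Art96}. So $f^H$ is a
transfer of $f$ exactly when $\Sigma(f^H)=(\Tr_s\Sigma)(f)$ for all
stable $\Sigma$. If $\Sigma$ has no unipotent constituent, both sides
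are zero, by Theorem \ref{thm:B}(3). For $\Sigma=S^H_\phi$, the
condition is the displayed one. The elements $z$ and $b(z)$ multiply
both sides of it by the same scalar.
\end{proof}

The last assertion is the compatibility of transfer with the Bernstein
center that Haines conjectured \cite{Hai}, at Iwahori level. Applied to
the units of the spherical Hecke algebras, it gives back the
homomorphism $b_\xi$ of \cite{CCH}.

\section{Appendix on cuspidal pairs}

\begin{lemma}\label{lemma:table}
Let $G$ be split, simple, and adjoint.
\begin{enumerate}
\item The number of conjugacy classes of cuspidal pairs is finite, and
it equals the number of unipotent supercuspidal representations.
\item Suppose that $(\phi,\rho)$ and $(\phi,\rho')$ are cuspidal, with
$\rho\ne\rho'$. Then the scalar $\rho(x)$ occurs for no other conjugacy
class of cuspidal pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is contained in Lusztig's classification \cite{Lus95b}; see
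also \cite{FOS20}.

For (2), a cuspidal pair amounts to an isolated element $x\in\hat G$
together with a cuspidal pair of $Z_{\hat G}(x)$ on which $Z(\hat G)$
acts trivially. These are classified in \cite{Lus84}; see also
\cite[\S\S20,21]{Lus86}. For $\hat G=\mathrm{SL}_n$ there are none. For
the other classical types, the pair comes from a product of two
symplectic groups or of two special orthogonal groups, so there is at
most one for each $x$. For the exceptional types, the following table
lists the type of $Z_{\hat G}(x)$, with the values $\rho(x)$ in
brackets. Each entry is a single conjugacy class of $x$, with one
cuspidal pair for each value, and $\mu_m^*$ is the set of primitive
$m$th roots of unity.
\[
\begin{array}{l|l|l}
\hat G&\text{one cuspidal pair}&\text{several cuspidal pairs}\\ \hline
G_2&G_2\,[1],\ \ A_1A_1\,[-1]&A_2\,[\mu_3^*]\\
F_4&F_4\,[1],\ \ B_4\,[1],\ \ C_3A_1\,[-1]
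   &A_2A_2\,[\mu_3^*],\ \ A_3A_1\,[\mu_4^*]\\
E_6&&A_2A_2A_2\,[\mu_3^*]\\
E_7&&A_3A_3A_1\,[\mu_4^*]\\
E_8&E_8\,[1],\ \ D_8\,[1],\ \ E_7A_1\,[-1]
   &E_6A_2\,[\mu_3^*],\ \ D_5A_3\,[\mu_4^*],\\
   &&A_4A_4\,[\mu_5^*],\ \ A_5A_2A_1\,[\mu_6^*]
\end{array}
\]
For each $\hat G$, every value in the last column occurs only once.
\end{proof}

\end{document}
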